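\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}\newcommand{\cD}{\mathcal D}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}\newcommand{\cF}{\mathcal F}
\newcommand{\eps}{\varepsilon}\newcommand{\dg}{\mathfrak d}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\curl}{curl}

\title{The correlation exponent and the condensate fraction\\ of two-dimensional bosons at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

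\begin{document}
\maketitle

\begin{abstract}
We determine all reduced density matrices of the dilute two-dimensional Bose gas to leading order, at every distance beyond the healing length and uniformly in the volume. The interaction is repulsive and compactly supported, with hard discs allowed. The temperature $T$ is arbitrary below a fixed multiple of the chemical potential. The one-particle density matrix lies between two power laws with exponent $(1+o(1))T/(4\pi\rho)$ and amplitude $(1+o(1))\rho$, and the higher density matrices are those of a field with constant modulus and Gaussian phase. In a box whose side is $L$ healing lengths, the condensate fraction is $L^{-T/(4\pi\rho)}+o(1)$.
\end{abstract}

\section{Introduction}

Let $\Lambda=\R^2/L\Z^2$. On the bosonic Fock space over $L^2(\Lambda)$ we study the operator
\begin{equation}\label{eq:K}
\cK=\bigoplus_{n\ge0}\Big(\sum_{j=1}^n-\Delta_{x_j}+\sum_{i<j}^n e^{2N}V(e^N(x_i-x_j))-4\pi n\Big)
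\end{equation}
and its Gibbs state $\langle\cdot\rangle$ at inverse temperature $\beta=1/T$. The potential $V:\R^2\to[0,\infty]$ is radial, vanishes for $|x|>R_0$ and is not zero almost everywhere. It is integrable, apart from a possible hard core $\{|x|<R_c\}$ on which $V=\infty$. Its scattering length $\mathfrak a>0$ is defined by
\[
\frac{2\pi}{\log(R/\mathfrak a)}=\inf\Big\{\int_{|x|<R}|\nabla\phi|^2+\tfrac12V|\phi|^2\;:\;\phi=1\text{ on }|x|=R\Big\},\qquad R>R_0 .
\]

Up to a choice of units, \eqref{eq:K} is the gas with the fixed potential $V$ at the small chemical potential $4\pi e^{-2N}$. Our unit of length is the healing length, and the density is $\rho=N(1+o(1))$. The choice $L=1$ gives the Gross--Pitaevskii regime. The thermodynamic limit is $L\to\infty$ at fixed $N$.

In the Gross--Pitaevskii regime, the energy and the condensation of the ground state were obtained in \cite{LSY,LS}. Caraci, Cenatiempo and Schlein proved condensation with an almost optimal rate \cite{CCS1} and then derived the excitation spectrum \cite{CCS2}. In the thermodynamic limit, the ground state energy is known to second order \cite{LY,FGJMO}, and there are expansions and bounds for the free energy \cite{DMS,MS,HJ}. Energy estimates control coherence only on limited length scales; see \cite{F,J} for three dimensions.

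At positive temperature there is no condensate in infinite volume \cite{H}. Kane and Kadanoff \cite{KK}, Berezinskii \cite{B} and Popov \cite{P} predicted what replaces it. The Bose field should behave as $\sqrt\rho\,e^{i\vartheta}$ with $\vartheta$ a Gaussian free field, so that correlations decay with the exponent $T/(4\pi\rho)$. We prove this prediction, including the value of the exponent and of the amplitude.

Let $b_x$ be the annihilation operator of the indicator function of $x+[0,1]^2$. With $|\cdot|$ the distance on the torus and $\langle x\rangle=1+|x|$, set
\begin{align}
\gamma^{(m)}&=\langle b_{x_1}^*\cdots b_{x_m}^*b_{y_1}\cdots b_{y_m}\rangle,\qquad\qquad \eta=\frac1{4\pi\beta N},\notag\\
\cE&=\sum_{i,j}\log\langle x_i-y_j\rangle-\sum_{i<j}\big(\log\langle x_i-x_j\rangle+\log\langle y_i-y_j\rangle\big).\label{eq:coulomb}
\end{align}
The Coulomb energy $\cE$ is bounded below by a constant depending only on $m$.

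\begin{theorem}\label{thm:main}
Let $V$ be as above, $m\ge1$ and $\beta_0,\eps>0$. There is $N_0$ such that
\begin{equation}\label{eq:main}
\Big|\log\frac{\gamma^{(m)}}{N^m}+\eta\,\cE\Big|\le\eps\,(1+\eta|\cE|)
\end{equation}
for all $N\ge N_0$, $L\ge N$, $\beta\ge\beta_0$ and all $x_i,y_i\in\Lambda$. In particular,
\[
e^{-\eps}N\langle x-y\rangle^{-(1+\eps)\eta}\le\langle b_x^*b_y\rangle\le e^{\eps}N\langle x-y\rangle^{-(1-\eps)\eta}.
\]
\end{theorem}

Since $N_0$ does not depend on $L$ or on the points, these bounds hold in the thermodynamic limit at fixed density, at all distances. They also describe how the condensate of the Gross--Pitaevskii regime disappears as the box grows.

\begin{cor}\label{cor}
Let $\cN$ be the particle number and $\cN_0$ the occupation of the constant function. As $N\to\infty$, uniformly in $L\ge N$ and $\beta\ge\beta_0$,
\[
\langle\cN\rangle=NL^2(1+o(1)),\qquad \frac{\langle\cN_0\rangle}{\langle\cN\rangle}=L^{-\eta}+o(1).
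\]
\end{cor}

Thus condensation is complete exactly when $T\log L\ll\rho$, and it is absent exactly when $T\log L\gg\rho$.

The closest earlier result on correlations of the planar gas is due to Seiringer and Ueltschi \cite{SU}, who proved exponential decay above the conjectured critical temperature. We know of no published power-law lower bound for this gas. In three dimensions, proofs of condensation in the thermodynamic limit have recently been announced \cite{O1,O2}. For classical lattice spins, the power-law upper and lower bounds are due to McBryan and Spencer \cite{McS} and to Fr\"ohlich and Spencer \cite{FS}; disordered versions are treated in \cite{DG,DEG}.

Theorem \ref{thm:main} is stated in the grand canonical ensemble. It does not reach temperatures near the transition, and it does not assert that an exact exponent exists at fixed $N$.

The upper bound in \eqref{eq:main} uses the complex gauge transformation of \cite{McS}, in the operator form of Koma and Tasaki \cite{KT}. Most of the work is in the lower bound. We cut almost all world lines into short pieces and sort the pieces at random into small groups. After conditioning, the ways of reconnecting them form exactly a model of integer flows, namely a multinomial dimer model in the sense of \cite{KP}, with rare defects. The constant comes out right because almost all particles take part.

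The flows are bounded and the defects are dependent, so the expansion of \cite{FS} does not apply. We keep its idea of removing integer constraints with spin waves, scale by scale. We implement it by a rejection sampling step with positive weights, which needs only convexity. The hierarchy of clusters used to organize the scales is of the kind introduced in \cite{Ga}.

Section \ref{sec:apriori} contains bounds on the density, and Section \ref{sec:lines} describes the local structure of the world lines. The flow model is constructed in Section \ref{sec:flows}, and Theorem \ref{thm:main} is proved in Section \ref{sec:proof}. The propositions used there are established in Sections \ref{sec:flowproof} and \ref{sec:lineproof} and in Appendix \ref{app}.

\section{A Priori Bounds}\label{sec:apriori}

Constants $C,c>0$ may depend on $V,\beta_0,m$. The symbol $o(1)$ refers to $N\to\infty$, uniformly in $L\ge N$ and $\beta\ge\beta_0$. We write $\Gamma$ and $d\Gamma$ for second quantization, $\cN_Q$ for the number of particles in $Q$, and $\|\cdot\|_p$ for Schatten norms. For a bounded function $W$, let $Z(W)=\Tr e^{-\beta(\cK-d\Gamma(W))}$, let $\langle\cdot\rangle_W$ be the corresponding Gibbs state, and let $Z=Z(0)$.

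\begin{prop}\label{prop:density}
The following hold for $N$ large.
\begin{enumerate}[i)]
\item If $|W|\le w$, then $\langle\cN_Q\rangle_W\le C_wN$ for every unit square $Q$.
\item For $\eps>0$ there are $w>0$ and $R_1\ge4$ such that $|\langle\cN_B\rangle_W-N|B||\le\eps N|B|$ whenever $|W|\le w$ and $B$ is a square with side in $[R_1,2R_1]$.
\item Let $Q$ be a square with side in a fixed compact subset of $(0,\infty)$. In the state $\langle\cdot\rangle$, the variable $\cN_Q/(N|Q|)$ tends to $1$ in every $L^p$, $p<\infty$, and $\PP(\cN_Q>\lambda N)\le e^{-c\lambda N}$ for $\lambda\ge C$.
\end{enumerate}
\end{prop}

The proof is in Appendix \ref{app}. We use parts i) and ii) through the identity
\begin{equation}\label{eq:logZ}
\log\frac{Z(W)}Z=\beta\int_0^1\langle d\Gamma(W)\rangle_{sW}\,ds .
\end{equation}

\begin{lemma}\label{lm:gauge}
For real Lipschitz $\varphi$ and $0<t\le\beta$,
\[
\|\Gamma(e^\varphi)e^{-\beta\cK}\Gamma(e^{-\varphi})\|_1\le Z(|\nabla\varphi|^2),\qquad
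\|\Gamma(e^\varphi)e^{-t\cK}\|_{\beta/t}\le Z(\varphi/t+|\nabla\varphi|^2)^{t/\beta}.
\]
\end{lemma}

\begin{proof}
We work at fixed particle number. Suppose that $U'=-A(s)U$, $U(0)=1$ and $\operatorname{Re}A(s)\ge A_0$. The energy estimate for the $k$-th antisymmetric power of $U$ bounds the product of the $k$ largest singular values of $U(t)$ by the same product for $e^{-tA_0}$. Hence $\|U(t)\|_p\le\|e^{-tA_0}\|_p$. The real part of $\Gamma(e^\varphi)\cK\Gamma(e^{-\varphi})$ is $\cK-d\Gamma(|\nabla\varphi|^2)$, which gives the first bound. For the second, take $U(s)=\Gamma(e^{s\varphi/t})e^{-s\cK}$.
\end{proof}

\section{The World Lines}\label{sec:lines}

By the Feynman--Kac formula \cite{Gi}, $Z$ is the total weight of all finite configurations $\Omega$ of closed world lines in $\Lambda\times\R/\beta\Z$. The weight is Wiener measure with generator $\Delta$, multiplied by $e^{4\pi t}e^{-U}$. Here $t$ is the total duration and $U\ge0$ is the time integral of the pair interaction. We write $\PP$ for the normalized measure and $\mathsf W^t_{xy}$ for the unnormalized Brownian bridge measure.

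Two paths \emph{hit} if they come within distance $R_0e^{-N}$ at a time interior to both of their time intervals. Paths that do not hit do not interact.

Fix $0<\eps<1/100$. From now on constants may depend on $\eps$. They do not depend on three further parameters, chosen in this order: a large number $\nu$, a small time $\theta$, and $N$.

Let $t_0=\beta/\lceil\beta\rceil$, and take $\theta$ with $t_0/\theta$ an integer. The multiples of $\theta$ are the \emph{slab times}. A \emph{point} of $\Omega$ is the position of a world line at a slab time. A \emph{step} is the part of a world line between consecutive slab times.

We divide $\Lambda$ into \emph{cells} $Q_u$, $u\in\Z_M^2$, of side $\ell=L/M\in[\eps_1\sqrt\theta,2\eps_1\sqrt\theta]$, and put $\bar n=N\ell^2$. A path is \emph{confined} if it stays within distance $\varrho=A\sqrt\theta$ of its starting point. Let $p_t^c(x,y)$ be the $\mathsf W^t_{xy}$-measure of the confined paths, and set
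\[
\cW=\{w\in\Z^2:|w|\ell\le\varrho/2\},\qquad \pi_w=\ell^2\inf_{x\in Q_0,\,y\in Q_w}p^c_\theta(x,y).
\]
We fix $A$ large and then $\eps_1$ small, depending only on $\eps$, so that
\begin{equation}\label{eq:pi}
\sum_{w\in\cW}\pi_w\ge1-\eps,\qquad \sum_{w\in\cW}\pi_ww_1^2\ge(1-\eps)\frac{2\theta}{\ell^2}.
\end{equation}

We \emph{mark} the points independently with probability $1-\eps$ and regard the marks as part of $\Omega$. A \emph{piece} is the part of a world line between consecutive marked points. A confined piece has \emph{type} $w\in\cW$ if it is a single step from some $Q_u$ to $Q_{u+w}$. It has \emph{type} $*$ if it consists of two steps and ends in the cell where it starts.

To measure the risk of collisions, we attach an independent \emph{ghost} to each point $x$ at time $s$. This is a two-sided Brownian motion through $(x,s)$ on $[s-2\theta,s+2\theta]$, with each side terminated at distance $2\varrho$ from $x$. Consider the ghost of $x$ and the step leaving $x$, terminated in the same way. Let $\dg(x)$ be the expected number, given $\Omega$, of other steps and ghosts that they hit. Hits between the ghost of a point and the two steps attached to that point are not counted. We call $x$ \emph{exceptional} if $\dg(x)>\theta^{1/2}$.

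A cell $Q$ is \emph{regular} at the slab time $s$ if the following hold.
\begin{itemize}
\item[(R1)] It contains at most $C_1\bar n$ points.
\item[(R2)] A Brownian motion started at time $s$ uniformly in $Q$, and run forward or backward for a time $\theta$, hits on average at most $C_1\theta$ steps of $\Omega$.
\item[(R3)] It contains at most $\theta^{1/4}\bar n$ exceptional points.
\item[(R4)] At least $c_1\bar n$ pieces of each type start in it.
\end{itemize}
A set $S$ of pairs $\xi=(Q,s)$ is \emph{separated} if any two of its cells with the same $s$ are at distance at least $N$. A family of events $E_\xi$ is \emph{negligible} if, for every $a>0$ and $N$ large, $\PP(\bigcap_{\xi\in S}E_\xi)\le N^{-a|S|}$ for all separated $S$.

\begin{prop}\label{prop:regular}
There are $C_1,c_1>0$ such that, for every sufficiently small $\theta$, the events ``$Q$ is not regular at time $s$'' are negligible.
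\end{prop}

For the sharp constant we also need a law of large numbers, but only in a single cell.

\begin{prop}\label{prop:lln}
Let $Y=\sum(\ell^2p^c_\theta(x,y))^{-1}$, where the sum is over the pieces of type $w$ starting in $Q$ at time $s$, and $x,y$ are their endpoints. Then $\E\big(Y/\bar n-(1-\eps)^2\big)^2\le C\theta+o(1)$.
\end{prop}

Both propositions are proved in Section \ref{sec:lineproof}.

\section{Reduction to Integer Flows}\label{sec:flows}

\subsection{The flow model}

The \emph{sites} are the elements of $\Z_M^2\times\{1,\dots,J\}$, where $J\le M$. The last coordinate is the \emph{layer}. An \emph{edge} is an ordered pair of sites $(x,y)$ with $y-x=(w,0)$, $w\in\cW$, or $y-x=e_3$. Loops are included. For a real function $j$ on the edges, $\partial j$ is the list of all out-degrees $\sum_yj_{(x,y)}$ and all in-degrees $\sum_xj_{(x,y)}$.

Let $\lambda_e>0$ be given weights. Suppose that a $\sigma$-algebra $\cD$ determines a set of \emph{closed} edges and a list $q$ of degrees. Define
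\begin{equation}\label{eq:flow}
\cZ(q')=\sum_{n:\ \partial n=q'}\ \prod_e\frac{\lambda_e^{n_e}}{n_e!},
\end{equation}
where $n$ takes nonnegative integer values and vanishes on the closed edges. A \emph{random flow} is a random variable $n$ whose law given $\cD$ is the summand of $\cZ(q)$, normalized.

\begin{prop}\label{prop:flow}
Given $m,\cW,\eps$ and $c_0>0$, there are $\alpha,\nu_0,M_0>0$ with the following property. Let $\nu\ge\nu_0$, $M\ge M_0$ and $K=c_0\nu$. Let $\pi_w'\in[3c_0,1]$, $w\in\cW$, be invariant under the symmetries of $\Z^2$, and put $\sigma=\sum\pi'_ww_1^2$. Suppose that a random flow and a random set of \emph{spoiled} sites satisfy:
\begin{itemize}
\item[(F1)] For every set $S$ of edges, the probability that each $e\in S$ has $n_e<3K$ and starts at an unspoiled site is at most $\alpha^{|S|}$.
\item[(F2)] There is $D_*\ge1/\alpha$ such that, for $D\in[D_*,D_*^{3/2}]$ and any $k$ locations at mutual distances at least $10D$, the probability that each has a spoiled site within distance $3D$ is at most $D^{-1000k}$.
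\item[(F3)] $\PP(n_e<\nu\pi_w')\le\alpha$ for every edge $e$ with displacement $(w,0)$.
\end{itemize}
Let $x_i,y_i$, $i\le m$, be sites, with $x_i$ and $y_i$ in the same layer. Let $\delta$ be the list of degrees with out-degrees $\sum_i(1_{x_i}-1_{y_i})$ and in-degrees zero. Then, with probability at least $1-\eps$,
\begin{equation}\label{eq:flowbound}
\frac{\sqrt{\cZ(q+\delta)\cZ(q-\delta)}}{\cZ(q)}\ge(1-\eps)\exp\Big(-\frac{(1+\eps)\,\cE}{2\pi\nu\sigma J}\Big),
\end{equation}
where $\cE$ is \eqref{eq:coulomb} evaluated at the horizontal coordinates of the sites.
\end{prop}

The proof is given in Section \ref{sec:flowproof}.

\subsection{The flow associated with the gas}\label{sub:gas}

Let $G=\lfloor\bar n/\nu\rfloor$ and $J=\min(G\beta/\theta,M)$. Starting from time $0$, we assign $G$ consecutive layers to each time slab until the $J$ layers are used. Note that $G\le J$, because $L\ge N$.

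Given $\Omega$, each piece independently receives at most one edge as its label. Consider a piece from $x\in Q_u$ to $y$, and let $h$ run over the layers of the slab in which it starts. Whenever the edge in question exists:
\begin{itemize}
\item a piece of type $w$ is labelled $((u,h),(u+w,h))$ with probability $(1-2\eps)\pi_w/(G\ell^2p_\theta^c(x,y))$;
\item a piece of type $0$ is labelled $((u,h),(u,h+1))$ with probability $\eps\pi_0/(G\ell^2p^c_\theta(x,y))$, if $h$ is not the last layer of the slab;
\item a piece of type $*$ is labelled $((u,h),(u,h+1))$ with probability $\eps\pi_0/(G\ell^2p^c_{2\theta}(x,y))$, if $h$ is the last layer of the slab.
\end{itemize}
Each of these probabilities lies in $[c/G,C/G]$, and a piece remains unlabelled with probability at least $\eps$.

Labelled pieces are called \emph{links}. The remaining paths form the \emph{background}. The first point of a link with label $e$ is a \emph{tail} at the starting site of $e$, and its last point is a \emph{head} at the final site of $e$. Thus the links match tails to heads along edges.

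The labelling probabilities cancel the dependence of the Wiener weights on the endpoints. Fix the background and the marked points, together with the sites of the tails and heads. Every matching along edges then gives a labelled configuration. A link on $e$ contributes a constant $\lambda_e$ times the \emph{normalized} law of a confined bridge. The only other factor that depends on the links is $e^{-U}$.

For each edge $e$, each tail at its start and each head at its end, we define a \emph{candidate} path on $e$. It is the link joining the two points if there is one. Otherwise it is an independent confined bridge, and is called \emph{fresh}. Two candidates are \emph{compatible} if they have different tails and different heads.

Let $\cD_0$ be generated by the data fixed above and by all candidates, without recording which of them are links. Given $\cD_0$, a matching has probability proportional to $e^{-U}\prod\lambda_e$, where $U$ is computed from the background and the candidates used.

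\begin{prop}\label{prop:gas}
Let $\pi_w'=(1-5\eps)\pi_w$. There is $c_0>0$ such that, for any $\alpha>0$, the following holds if $\nu$ is large, then $\theta$ small, then $N$ large. There are $\cD\supset\cD_0$ and a $\cD$-measurable set of closed edges such that:
\begin{enumerate}[i)]
\item $\cD$ determines the links on the closed edges. Candidates on the other edges hit neither the background, nor a compatible link on a closed edge, nor a compatible candidate on an edge that is not closed.
\item The numbers $n_e$ of links on the edges that are not closed form a random flow satisfying (F1)--(F3).
\end{enumerate}
\end{prop}

\begin{proof}
Let $\omega$ be a candidate from $x$ to $y$. Its \emph{load} is the sum of two terms. The first is the number of steps of $\Omega$ that it hits, omitting the links that leave $x$ or enter $y$. The second is the expected number of ghosts of marked points other than $x,y$ that it hits.

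The law of the first half of a fresh candidate is at most $C$ times that of the corresponding part of the ghost of $x$. The same holds for the second half and the ghost of $y$. Hence, for every fixed path $\omega'$,
\begin{equation}\label{eq:ghost}
\PP(\omega\text{ hits }\omega')\le C\,\PP(\text{the ghost of $x$ or of $y$ hits }\omega').
\end{equation}
The mean load of a fresh candidate is therefore at most $C(\dg(x)+\dg(y))$. The load of a link is at most the sum of $\dg$ over the starting points of its steps. Call an edge \emph{overloaded} if it carries more than $\theta^{-1/8}$ candidates, or a candidate with load above $\theta^{1/4}$.

\emph{Construction.} Being overloaded depends on the matching, so we cannot condition on it directly. Draw a second matching, independent of the first given $\cD_0$, and let $\Omega'$ be the resulting configuration. First close the edges that are overloaded for $\Omega'$, and reveal the links of $\Omega$ on them. Then close every edge with a candidate that hits the background, a compatible revealed link, or a compatible candidate on an edge not overloaded for $\Omega'$. Reveal the links of $\Omega$ on these edges too.

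Let $\cD$ contain $\cD_0$, the second matching and the revealed links. Then i) holds, so $U$ does not depend on the rest of the matching. If $q$ lists the numbers of remaining tails and heads, there are $\prod q!/\prod_e n_e!$ matchings with given $n$. Thus $n$ is a random flow.

Call a site spoiled if, in $\Omega$ or in $\Omega'$, some cell within distance $20\varrho$ is irregular at a slab time within $10\theta$. Each location in (F2) has at most $CN^9$ possible irregular pairs $(Q,s)$ as a witness if we take $D_*=N^2$. A fixed fraction of the witnesses forms a separated set. Hence Proposition \ref{prop:regular} gives (F2).

\emph{Proof of (F1).} Call a family of events indexed by edges $a$-\emph{sparse} if it satisfies the bound in (F1) with $\alpha=a$. The graph has bounded degree. It therefore suffices to check such a bound for edges at a sufficiently large fixed distance from each other, at the price of replacing $a$ by $a^c$. Finite unions of sparse families are sparse in the same sense. We consider three families, and we condition on the relevant configuration throughout.

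(a) By (R4), the mean number of links on an unspoiled edge is at least $c_2\nu$. Labels are independent. Taking $c_0\le c_2/12$, the exponential Chebyshev inequality shows that having fewer than $3K$ links is $e^{-c\nu}$-sparse.

(b) A candidate is specified by one or two labelled pieces. By (R1), an edge carries on average at most $C\nu^2$ candidates. By (R3), on average at most $C\nu^2\theta^{1/4}$ of them involve an exceptional point. The others have mean load at most $C\theta^{1/2}$. Far apart edges involve distinct pieces, so these first moment bounds multiply. Being overloaded, for $\Omega$ or for $\Omega'$, is thus sparse with a constant that tends to zero with $\theta$. This also covers candidates that hit the background or a compatible link, since their load is at least one.

(c) Finally, work in $\Omega'$. Suppose a candidate on $e$ hits a compatible candidate $\omega'$ on an edge $e'$ that is not overloaded. The first candidate must be fresh, because $\omega'$ has load less than one. Say that two edges \emph{meet} if they have a common site, and that they are \emph{near} if some edge meets both.

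If $e'$ is near $e$, then by \eqref{eq:ghost} the expected number of such pairs of candidates is at most $C\nu^4\theta^{1/4}$. These bounds multiply as in (b).

Suppose instead that each $e\in S$ has a partner $e'$ that is not near it. There is a subset $S'$ with $|S'|\ge c|S|$ whose elements are near neither each other nor any of their partners. There are at most $2^{|S|}$ choices of $S'$, and we fix one. Condition on the links on all edges not meeting $S'$, and on the candidates on all edges not near $S'$. The remaining pieces are still labelled independently, with probabilities at most $C/G$.

For a marked point $x$, let $y(x)$ be the expected number of revealed candidates that its ghost hits, counting only those on non-overloaded edges and not having $x$ as an endpoint. Only $CG$ edges are within reach. Hence the sum of $y(x)$ over the marked points of a cell is at most $CG\theta^{-1/8}\theta^{1/4}$. By \eqref{eq:ghost}, the expected number of fresh candidates on $e\in S'$ that hit such a revealed candidate is at most
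\[
CG^{-2}\,\bar n\cdot G\theta^{1/8}\le C\nu\theta^{1/8}.
\]
These bounds again multiply over $S'$. This proves (F1).

By Proposition \ref{prop:lln}, the conditional mean number of links on an edge with displacement $(w,0)$ is close to $(1-2\eps)(1-\eps)^2\nu\pi_w$, with probability close to one. Its conditional variance is at most its mean. Together with the bounds on closed edges, this gives (F3).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

It suffices to prove \eqref{eq:main} with $\eps$ replaced by $C_m\eps$, where $C_m$ depends only on $m$.

\begin{proof}[Proof of the upper bound]
Let $\cG$ be the Green function of $-\Delta$ on $\Lambda$. Up to an additive constant, $\cG(x)=-(2\pi)^{-1}\log|x|+O(1)$, and $|\nabla^k\cG(x)|\le C|x|^{-k}$ for $k=1,2$. Put $b=1/(2\beta N)$ and
\[
\varphi=b\sum_i\big(\cG(\cdot-y_i)-\cG(\cdot-x_i)\big).
\]
Modify $\varphi$ within a bounded distance of the $2m$ unit squares so that it is constant on each of them and $|\nabla\varphi|\le Cb$. Then
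\[
s:=\sum_i(\varphi(y_i)-\varphi(x_i))=b\,(\cE/\pi+O(1)),\qquad \int|\nabla\varphi|^2=b^2(\cE/\pi+O(1)).
\]
The second formula remains true if $|\nabla\varphi|^2$ is replaced by its maximum on each square of a tiling as in Proposition \ref{prop:density} ii). By \eqref{eq:logZ},
\[
\log\big(Z(|\nabla\varphi|^2)/Z\big)\le(1+\eps)\beta Nb^2(\cE/\pi+C).
\]
Let $O=b_{x_1}^*\cdots b_{y_m}$, and let $\Pi$ project onto the states with at most $\lambda N$ particles in each of the $2m$ squares. Then $\|O\Pi\|\le(\lambda N+m)^m$ and $\Gamma(e^\varphi)O\Pi\,\Gamma(e^{-\varphi})=e^{-s}O\Pi$. Lemma \ref{lm:gauge} bounds $\langle O\Pi\rangle$, and Cauchy--Schwarz bounds the remainder. We obtain
\[
N^{-m}\gamma^{(m)}\le(1+o(1))\lambda^me^{-(1-\eps)\eta\cE}+C\langle1-\Pi\rangle^{1/2}.
\]
If $\eta\cE$ exceeds a large constant, take $\lambda=\eta\cE$. Otherwise take $\lambda=1+\eps$. In both cases Proposition \ref{prop:density} iii) gives the claim.
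\end{proof}

\begin{proof}[Proof of the lower bound]
Choose the parameters according to Propositions \ref{prop:flow} and \ref{prop:gas}. Let $Q_i\subset x_i+[0,1]^2$ and $Q_i'\subset y_i+[0,1]^2$ be $2m$ distinct cells, and put
\[
g=\Big\langle\prod_ia^*(1_{Q_i})\prod_ia(1_{Q_i'})\Big\rangle .
\]
Then $Zg$ is the weight of the configurations in which, for each $i$, a world line begins in $Q_i$ at time $0$ and a world line ends in $Q_i'$ at time $\beta$. We mark and label such configurations as before, regarding the $2m$ endpoints as marked.

Fix layers $h_1,\dots,h_m\le G$, and let $\hat x_i,\hat y_i$ be the sites in layer $h_i$ over $Q_i,Q_i'$. Given $\cD$, we build open configurations as follows. Add a tail at $\hat x_i$, placed uniformly in $Q_i$, and draw fresh candidates from it. Choose one of the $q_{\hat y_i}$ remaining tails at $\hat y_i$ and leave it unmatched; here $q_x$ is the out-degree at $x$. Then match all other remaining tails and heads along edges that are not closed.

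An open labelled configuration determines $h_i$, which is the layer of the link leaving the new point. It therefore also determines the site of the unmatched tail, so nothing is counted twice. The marking factors $1-\eps$ of the unmatched tails only decrease the weight.

Let $\mathcal A$ be the event that the new candidates hit neither the background nor any compatible candidate. On $\mathcal A$ the interaction $U$ is unchanged. Counting matchings gives
\begin{equation}\label{eq:open}
g\ge\sum_{h_1,\dots,h_m}\E\Big[1_{\mathcal A}\prod_i\ell^2(q_{\hat x_i}+1)\,\frac{\cZ(q+\delta)}{\cZ(q)}\Big].
\end{equation}

We claim that $\mathcal A$ is likely. By (R1), (R2) and \eqref{eq:sausage} below, the ghost of a uniform point hits on average at most $C\theta$ steps and ghosts. By (R3), none of the relevant heads is exceptional, except with probability $C\nu\theta^{1/4}+o(1)$. Each point is an endpoint of at most $C\nu$ candidates on average. Applying \eqref{eq:ghost} to the new and to the fresh candidates gives $\PP(\mathcal A^c)\le C\nu^2\theta^{1/4}+o(1)\le\eps$.

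Since $g$ is real, \eqref{eq:open} also holds with $Q_i$ and $Q_i'$ interchanged and with $-\delta$ in place of $\delta$. We average the two bounds and use the arithmetic-geometric mean inequality inside the expectation. By (F3) and \eqref{eq:pi}, if $\alpha$ is small, all $q_{\hat x_i},q_{\hat y_i}$ are at least $(1-6\eps)\nu$ with probability $1-\eps$. Proposition \ref{prop:flow} now yields
\[
g\ge(1-C_m\eps)\,(G\nu\ell^2)^m\exp\Big(-\frac{(1+\eps)(\cE+C|\log\ell|)}{2\pi\nu\sigma J}\Big).
\]
Here $G\nu\ell^2=N\ell^4(1+o(1))$. If $J=G\beta/\theta$, then \eqref{eq:pi} gives $2\pi\nu\sigma J\ge(1-7\eps)\,4\pi\beta N$. If $J=M$, the exponent is $O(M^{-1}\log M)=o(1)$.

The density matrices have nonnegative kernels. We may therefore sum over the $(1-O(\ell))\ell^{-4m}$ choices of cells, which gives the lower bound in \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
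The first statement follows from Proposition \ref{prop:density} iii). By translation invariance, $\langle\cN_0\rangle=\int_\Lambda\langle b_x^*b_0\rangle\,dx$. We have $L^{-2}\int_\Lambda\langle x\rangle^{-a}dx=L^{-a}(1+O(a))$ for $0\le a\le1$, and $|L^{-(1\pm\eps)\eta}-L^{-\eta}|\le\eps$. The second statement now follows from Theorem \ref{thm:main}.
\end{proof}

\section{Analysis of the Flow Model}\label{sec:flowproof}

We prove Proposition \ref{prop:flow}. Constants in this section depend only on $m,\cW,c_0$. If $n$ were real-valued, we could shift it by a slowly varying flow with degrees $\delta$ and estimate the cost by Taylor's formula. We construct an exact representation of \eqref{eq:flow} in which this shift is allowed.

\subsection{Removing one integer constraint}

Let $u_e\in(0,1)$ be independent with density $pu^{p-1}$, where $p=10^5$. Define the convex functions
\[
V_e(t)=\log\Gamma(t+1)-t\log\lambda_e+\frac{\sqrt K}{t-K-\sqrt Ku_e}\qquad\text{for }t>K+\sqrt Ku_e,
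\]
and $V_e=\infty$ otherwise; here $\Gamma$ is Euler's function. Independently declare each edge \emph{free} with probability $e^{-V_e(n_e)}n_e!/\lambda_e^{n_e}$, and \emph{frozen} otherwise. Closed edges are frozen. An edge with $n_e\ge3K$ is frozen with probability at most $K^{-1/2}$.

Starting from $j=n$, we shall modify the flow by a sequence of random trials. The \emph{history} $h$ records the initial frozen set and the outcomes of the trials. At every stage, for all integer $q'$,
\begin{equation}\label{eq:rep}
\cZ(q')=\sum_h\int_{\partial j=q'}W_h\,d\mu_h,\qquad W_h(j)=F_h(j)\prod_{e\text{ free}}e^{-V_{e,h}(j_e)}.
\end{equation}
The measure $\mu_h$ depends only on $h$, and initially it is counting measure on the integer flows. The factor $F_h\ge0$ depends only on $\cD$ and on the variables $j_e,u_e$ of frozen edges. Given $\cD$ and $u$, the law of $(h,j)$ is the normalized integrand in \eqref{eq:rep} for $q'=q$. We drop the index $h$.

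Let $a$ be a real flow supported on free edges, with $\partial a=0$, such that $\mu$ is invariant under translation by $a$. A \emph{trial along $a$} proposes $j\to j+sa$, where $s\in(-1,1)$ has density $1-|s|$. It accepts with probability
\begin{equation}\label{eq:accept}
\frac{W^+(j+sa)}{(1-|s|)W(j)+|s|W(j+\operatorname{sgn}(s)a)},\qquad W^+(j)=\sqrt{W(j+a)W(j-a)}.
\end{equation}
This ratio is at most one. Indeed, $g(t)=-\log W(j+ta)$ is convex, so $W^+(j+sa)\le W(j)^{1-s}W(j+a)^s$ for $0\le s\le1$.

The point $j+sa$, $0<s<1$, can be proposed from $j$ or from $j+a$, and the two weights add up to the denominator in \eqref{eq:accept}. The accepted part of $W\,d\mu$ is therefore exactly $W^+d\mu^+$, where $\mu^+$ is the average of the translates of $\mu$ by $sa$, $0<s<1$. This has two consequences.
\begin{itemize}
\item After a success, the measure keeps its previous invariances and becomes invariant under \emph{all real multiples} of $a$. Each $V_e$ is replaced by $\frac12(V_e(\cdot+a_e)+V_e(\cdot-a_e))$.
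\item After a failure, we keep $j$ and freeze the support of $a$. The rejection probability depends only on these edges and is absorbed into $F$.
\end{itemize}
Thus \eqref{eq:rep} is preserved.

For a free edge, let $y_e$ be the distance from $j_e$ to the left end of the domain of $V_e$, and put $X_e=1+(\sqrt K/y_e)^3$. For a frozen edge put $X_e=1$. On free edges,
\begin{equation}\label{eq:curv}
V_e''(j_e+t)\le16X_e/K\qquad\text{for }|t|\le y_e/2 .
\end{equation}
Call a trial \emph{smooth} if $\sum a_e^2X_e\le\sqrt K$, and \emph{rough} otherwise. After a failure this property depends only on frozen edges, so we may record it in the history.

\begin{lemma}\label{lm:trial}
Given the history, the probability that a trial is smooth and fails is at most $CK^{-1/4}$.
\end{lemma}

\begin{proof}
Let $k=\lfloor K^{1/4}/4\rfloor$. For a smooth trial $k|a_e|\le y_e/4$, so \eqref{eq:curv} gives $g''\le k^{-2}$ on $[-k,k]$. Hence
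\[
e^{k|g'(0)|}\le e^{1/2}\,\frac{W(j+ka)+W(j-ka)}{W(j)}.
\]
By the invariance of $\mu$, the right side has conditional expectation at most $2e^{1/2}$. Therefore $\E[|g'(0)|;\text{smooth}]\le4/k$. For a smooth trial, \eqref{eq:accept} is at least $1-C|g'(0)|-Ck^{-2}$.
\end{proof}

The trials will be arranged in rounds, with disjoint supports within each round. There will be a bounded number of preliminary rounds with $|a_e|\le C$, followed by rounds $k=0,1,\dots$ with $|a_e|\le4^{-k}$. The next lemma is the reason for introducing the variables $u_e$.

\begin{lemma}\label{lm:tail}
There is a random variable $X$ with $\PP(X>x)\le Cx^{-2000}$ such that, before or after any given round,
$\E\prod_ef_e(X_e)\le\prod_e\E f_e(X)$
for all nonnegative nondecreasing functions $f_e$.
\end{lemma}

\begin{proof}
At the current value $j_e$, the singular part of $V_e$ equals the average of $\sqrt K/(y_e+2\sum_i\epsilon_i|a_e^{(i)}|)$. Here $a^{(i)}$ are the earlier successful directions and the $\epsilon_i\in\{0,1\}$ are independent and uniform. This average is at most $\sqrt K/y_e$.

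If $y_e\le t\sqrt K$ with $t\le1$, it is at least $ct^{-1/2}$. Indeed, with probability at least $c\sqrt t$ the $\epsilon_i$ vanish for all rounds before $\lceil\log_4(1/t)\rceil$, and the later rounds contribute at most $3t$ to the denominator.

Now replace $u_e$ by $u_e/2$ on a free edge, keeping $h$ and $j$ fixed. This increases $y_e$ by $\sqrt Ku_e/2$ and affects no other factor in \eqref{eq:rep}. If $y_e\le t\sqrt K$ and $u_e>t^{1/4}$, the old weight, including the law of $u_e$, is at most
\[
2^p\exp(-ct^{-1/2}+2t^{-1/4})\le Ct^p
\]
times the new one. This can be done on any set of edges simultaneously. The events $u_e\le t^{1/4}$ are independent and have probability $t^{p/4}$. Split a set $S$ of edges according to the two cases and take the geometric mean of the two bounds. This gives
\[
\PP\big(e\text{ is free and }y_e\le t_e\sqrt K\text{ for all }e\in S\big)\le\prod_{e\in S}Ct_e^{p/8}.
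\]
The lemma follows from the layer cake formula.
\end{proof}

\subsection{The multiscale construction}

We regard the sites as the centers of the unit cubes of a cubical complex filling the slab $(\R/M\Z)^2\times[0,J]$. A nearest-neighbor flow $f$ on the sites is then a $2$-cochain vanishing on the top and bottom planes, and its divergence is $df$. We turn $f$ into a function on our edges by setting
\[
(\Theta_0f)_{(x,x+e_i)}=f(x,x+e_i),\qquad (\Theta_0f)_{(x,x)}=-\sum_{i=1}^3f(x-e_i,x),
\]
and zero elsewhere. Then $\Theta_0f$ has out-degrees $df$ and in-degrees zero.

The \emph{elementary cycles} are the images under $\Theta_0$ of the unit flows around plaquettes, together with
\[
c_{x,w}=1_{(x,x+w)}-1_{(x+w,x+w)}-\Theta_0\gamma_{x,w},\qquad w\in\cW .
\]
Here $\gamma_{x,w}$ is a translation covariant choice of horizontal lattice path from $x$ to $x+w$. These are integer flows with zero degrees. For a function $\chi$ on the vertices of the complex, let $\curl\chi$ be the sum of the plaquette cycles of the first layer, each weighted by the value of $\chi$ at the bottom vertex beneath it.

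In the preliminary rounds we try every elementary cycle whose edges are all free when its turn comes. Fix $r_0$ much larger than the diameter of these cycles. The \emph{halo} of an edge is the set of vertices within distance $r_0$ of it. Let $P_0$ be the union of the halos of the edges that are frozen after the preliminary rounds. From now on:
\begin{itemize}
\item[(I1)] $\mu$ is invariant under integer flows, and under real multiples of every elementary cycle that contains no frozen edge.
\end{itemize}

Let $D_{k+1}=D_k^{3/2}$, with $D_0$ a large constant. Round $k$ starts from a set $P_k\subset P_0$ and a list of balls, initially empty, with the following properties.
\begin{itemize}
\item[(I2)] The halo of each frozen edge is contained in $P_k$ or in one of the balls.
\item[(I3)] $\mu$ is invariant under $\curl\chi$ whenever $\chi$ is integer-valued on $P_k$ and constant on each ball.
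\end{itemize}
For $k=0$, (I3) follows from (I1).

A \emph{cluster} is a nonempty subset of $P_k$ with diameter at most $20D_k$ and distance more than $D_{k+1}$ from the rest of $P_k$. In each cluster we choose a vertex $z$, called a \emph{$k$-center}. At the end of the round we add the ball $B(z,4D_k^{5/4})$ to the list.

Let $\phi_k$ be the map that collapses each $B(z,5D_k^{5/4})$ to $z$, is the identity outside the balls $B(z,D_{k+1}/2)$, and is radially affine in between. Its Lipschitz constant is $1+O(D_k^{-1/4})$. Consequently
\[
\Phi_k=\phi_{k-1}\circ\dots\circ\phi_0
\]
is $2$-Lipschitz, moves points by at most $D_k$, and is constant on each ball listed before round $k$.

For each cluster we make trials along $\curl\psi_r$, for $r=30D_k,\ 4\cdot30D_k,\ 4^2\cdot30D_k,\dots\le D_k^{5/4}$, and stop at the first success. Here
\[
\psi_r=\min\big\{1,\,(2-|\Phi_k(\cdot)-z|/r)_+\big\}.
\]
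This function equals $1$ on the cluster, vanishes on the rest of $P_k$, and is constant on each earlier ball. By (I2) and (I3) the trials are allowed. Their supports lie in disjoint shells, and $|\curl\psi_r|\le C/r$. At least $\frac1{10}\log D_k$ trials are available.

We obtain $P_{k+1}$ by deleting the clusters with a success. Property (I2) persists. To check (I3), let $\chi$ be integer-valued on $P_{k+1}$ and constant on all balls. Subtract $\chi(z)\psi_r$ for each successful trial. The result satisfies the conditions of (I3) for round $k$, and $\mu$ is invariant under real multiples of the successful $\curl\psi_r$.

We perform round $k$ as long as $D_{k+1}\le M/10$, and let $\Phi$ be the final map. Call a location \emph{clear} if, for every $k$, there is no $k$-center within distance $D_{k+1}$ of it.

\begin{lemma}\label{lm:clear}
Let $D_0$ be large, and then $K$ large and $\alpha$ small. With probability at least $1-1/D_0$, the last set $P_k$ is empty. Any given location is clear with probability at least $1-1/D_0$.
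\end{lemma}

\begin{proof}
Let $E_k(z)$ be the event that $P_k$ meets $B(z,D_k)$. If $D_k<D_*$, we also require that $B(z,3D_k)$ contain no spoiled site. We claim that
\begin{equation}\label{eq:induction}
\PP\big(E_k(z_1)\cap\dots\cap E_k(z_l)\big)\le D_k^{-20l}
\end{equation}
whenever the $z_i$ are at mutual distances at least $10D_k$.

For $k=0$, each $z_i$ has an initially frozen edge, a smooth failure or a rough preliminary trial within distance $2D_0$. By (F1) and Lemmas \ref{lm:trial} and \ref{lm:tail}, the probability is at most $[CD_0^3(\alpha+K^{-1/4})^c]^l$.

For the induction step, $E_{k+1}(z)$ implies one of four alternatives.

(a) A vertex of $P_k\cap B(z,D_{k+1})$ lies in no cluster, and (d) below does not occur. Then $B(z,2.1D_{k+1})$ contains two vertices of $P_k$ more than $20D_k$ apart. Hence $E_k$ occurs at two points of a fixed $D_k$-net, at distance at least $10D_k$. There are at most $CD_k^3$ such pairs. By induction, this alternative costs $CD_k^{-37}$ per location.

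(b) All trials of a cluster meeting $B(z,D_{k+1})$ are smooth failures. There are boundedly many such clusters. By Lemma \ref{lm:trial}, the cost per location is $C(CK^{-1/4})^{(\log D_k)/10}\le D_k^{-1000}$.

(c) A trial of such a cluster is rough. Then $\sum X_e>c\sqrt Kr^2$ for some center and some $r$, where the sum is over the at most $Cr^2$ edges of the first layer within distance $3r$ of the center. Since supports are disjoint, we may evaluate $X_e$ before the round. The indicator of this event is at most
\[
\sum_e1(X_e>r)+e^{-c\sqrt Kr}\prod_ee^{\min(X_e,r)/r}.
\]
For independent copies of $X$, its mean is at most $Cr^{-1998}+e^{-c\sqrt Kr+Cr}$. We sum over centers and radii. Different locations involve disjoint sets of edges, so Lemma \ref{lm:tail} gives a cost $D_k^{-1000}$ per location.

(d) $D_k<D_*\le D_{k+1}$, and $B(z,3D_{k+1})$ contains a spoiled site. By (F2), this costs $D_k^{-1000}$ per location.

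Among $l$ locations, either $0.9\,l$ satisfy (a), or $l/30$ satisfy one and the same other alternative. The total probability is at most $(CD_k^{-33})^l\le D_{k+1}^{-20l}$, which proves \eqref{eq:induction}.

The lemma follows from the case $l=1$ by union bounds. For the last $k$ we use $J\le M<10D_k^{3/2}$. The condition on spoiled sites at scales below $D_*$ is removed by (F2).
\end{proof}

\subsection{Proof of Proposition \ref{prop:flow}}

We restrict to histories for which the last $P_k$ is empty and the $2m$ sources $x_i,y_i$ are clear. The map $\phi_k$ is the identity within distance $D_{k+1}/2$ of a clear location. It follows that $\Phi$ is the identity near every clear location, and that it moves a point at distance $d$ from a source by at most $CD_0^{-1/4}d$.

\emph{Construction of the shift.} Let $\cG$ now be the Green function of $(\R/M\Z)^2$. Let $\vartheta_i$ be an $\R/\Z$-valued function of the horizontal coordinates whose gradient is $\nabla^\perp(\cG(\cdot-x_i)-\cG(\cdot-y_i))$ plus a constant vector of size $O(1/M)$. The constant is chosen to make the periods integers.

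Define a $1$-cochain $a_i$ by integrating $d\vartheta_i$ along the segment from $\Phi(v)$ to $\Phi(v')$, for adjacent vertices $v,v'$. Segments meeting a singularity are perturbed slightly. Then $a_i$ vanishes in every ball, and $da_i$ is integer-valued. Moreover $a_i-d\chi_i$ is integer-valued, where $\chi_i\in[0,1)$ represents $\vartheta_i\circ\Phi$ and is constant on each ball.

Let $r_i$ be the horizontal distance to $\{x_i,y_i\}$, and let $z_i$ be the common height of these two sites. Define $\zeta_i=0$ at heights up to $\max(0,z_i-r_i/2)$, $\zeta_i=1$ at heights from $\min(J,z_i+r_i/2)$ on, and interpolate linearly in the height. For a cochain $a$, let $\zeta a$ denote its product with the value of $\zeta$ at the vertex of each cell with the largest coordinates. Put
\[
f_i=\zeta_i\,da_i-d(\zeta_ia_i),\qquad f=\sum_if_i .
\]
On each face, $f_i$ is a sum of values of $a_i$ multiplied by differences of $\zeta_i$. Hence it vanishes in the balls and on the top and bottom planes. It is supported in the cone where the height differs from $z_i$ by at most $r_i/2+2$, and there
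\begin{equation}\label{eq:fi}
|f_i|\le\frac C{(1+r_i)\min(1+r_i,J)}.
\end{equation}
In this cone, the bound on the displacement of $\Phi$ shows that $da_i$ consists only of two opposite vertical unit flows through $x_i$ and $y_i$. Along these two columns $\zeta_i$ jumps from $0$ to $1$ at the sources. Thus $\zeta_i\,da_i$ is integer-valued and, after fixing the sign of $\vartheta_i$, we have $df_i=1_{x_i}-1_{y_i}$.

Let $\zeta_0$ be $0$ on the bottom plane and $1$ at all other vertices. Then
\[
f_i=\big[\zeta_0\,da_i-d(\zeta_0a_i)\big]+(\zeta_i-\zeta_0)\,da_i-d\big((\zeta_i-\zeta_0)a_i\big).
\]
Apply $\Theta_0$. The first term becomes $\pm\curl\chi_i$ plus an integer flow, and the second becomes an integer flow. The third becomes a real combination of plaquette cycles which, by (I2), contain no frozen edge. By (I1) and (I3), $\mu$ is invariant under $\Theta_0f$.

Finally, we distribute $f$ over all horizontal edges. With $f(x)=(f(x,x+e_1),f(x,x+e_2))$, set
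\[
a=\Theta_0f+\sum_{x,w}\frac{\pi_w'}\sigma\,\big(w\cdot f(x)\big)\,c_{x,w}.
\]
Then $\partial a=\delta$, the flow $a$ vanishes on frozen edges, and $\mu$ is invariant under $a$. Where $f$ is constant and horizontal, the symmetry of $\pi'$ gives
\begin{equation}\label{eq:spread}
a_{(x,x+w)}=\frac{\pi_w'}\sigma\,w\cdot f,\qquad \sum_w\frac{a_{(x,x+w)}^2}{\nu\pi_w'}=\frac{|f|^2}{\nu\sigma}.
\end{equation}

\emph{Cost of the shift.} By \eqref{eq:rep}, Cauchy--Schwarz and Taylor's formula,
\begin{equation}\label{eq:cost}
\frac{\sqrt{\cZ(q+\delta)\cZ(q-\delta)}}{\cZ(q)}\ge\E\big[e^{-I/2}\,\big|\,\cD\big],\qquad I=\sum_ea_e^2\sup_{|t|\le|a_e|}V_e''(j_e+t).
\end{equation}
We put $I=\infty$ for the excluded histories, and also if $|a_e|>y_e/2$ for some free edge. The latter event implies $a_e^2X_e\ge K/4$. The fourth power of the bound \eqref{eq:fi} is summable, so by Lemma \ref{lm:tail} this event has probability at most $CK^{-2}$. Outside it we split $I$ into three parts.

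Edges within horizontal distance $2J+r_0$ of a source contribute at most $C/K$ in expectation, by \eqref{eq:fi} and \eqref{eq:curv}.

For the other edges, each $\zeta_i$ is the height divided by $J$. Let $\vartheta=\sum\vartheta_i$, and let $r$ be the horizontal distance to the nearest source. Then $|a_e|\le C\varpi/J$, where $\varpi$ is the maximum of $|\nabla\vartheta|$ within distance $r/2$. Summing over one layer of this region,
\[
\sum|\nabla\vartheta|^2\le\cE/\pi+C,\qquad \sum\varpi^2\le C(\cE+C).
\]
The second bound uses the mean value property of the harmonic field $\nabla\vartheta$.

Call such an edge \emph{typical} if its starting site is clear and, in case it has displacement $(w,0)$, if $n_e\ge\nu\pi_w'$. Near a clear site $\Phi$ is the identity. There $a$ vanishes on vertical edges, and the first formula in \eqref{eq:spread} holds with $f=\pm\nabla^\perp\vartheta/J$, up to an error $O(J^{-1}r^{-2})$. Since $|j_e-n_e|\le C$, a typical horizontal edge has $y_e\ge K$, and the supremum in \eqref{eq:cost} is at most $(1+C/K)/(\nu\pi_w')$. The typical edges thus contribute at most
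\[
\Big(1+\frac CK\Big)\frac{\cE/\pi+C}{\nu\sigma J}.
\]

By Lemma \ref{lm:clear} and (F3), an edge fails to be typical with probability at most $D_0^{-1}+\alpha$. By \eqref{eq:curv}, Lemma \ref{lm:tail} and Cauchy--Schwarz, such edges contribute at most $C(D_0^{-1}+\alpha)^{1/2}(\cE+C)/(\nu J)$ in expectation.

Choose $D_0$ large, and then $\nu_0$ large and $\alpha$ small. Markov's inequality gives
\[
I\le\eps+\frac{(1+\eps)\cE}{\pi\nu\sigma J}
\]
with probability at least $1-\eps^2/2$. With probability at least $1-\eps$, the conditional probability of this event given $\cD$ is at least $1-\eps/2$. Then \eqref{eq:cost} implies \eqref{eq:flowbound}. \qed

\section{Analysis of the World Lines}\label{sec:lineproof}

\subsection{Comparison with free paths}

Let $\mathcal S$ be the area swept by a disc of radius $R_0e^{-N}$ along a Brownian path of duration at most $C\theta$. For fixed $\theta$ and $N$ large,
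\begin{equation}\label{eq:sausage}
\E\,\mathcal S^k\le k!\,(C\theta/N)^k,\qquad k\ge1 .
\end{equation}
The case $k=1$ is the classical estimate for the planar Wiener sausage \cite{Sp}. The general case follows by ordering the hitting times of $k$ points and using the strong Markov property. We apply \eqref{eq:sausage} to the difference of two paths. In that case $\mathcal S$ is the area of the set of relative translations for which they hit.

By the pigeonhole principle, finite unions of negligible families are negligible. For the same reason, we may assume that all times in a separated set are congruent modulo $t_0$. The \emph{windows} $[s-t_0/2,s+t_0/2]$ are then equal or disjoint.

Let $\mathsf T=e^{-t_0\cK}$ and $n_\beta=\beta/t_0$. Inserting a functional $F\ge0$ of the paths in one window into the Feynman--Kac formula replaces the kernel of $\mathsf T$ by a kernel $\mathsf T_F$. If $\mathsf T_{F_i}\le\mathsf T_i'$ pointwise, for functionals $F_i$ in distinct windows, H\"older's inequality gives
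\begin{equation}\label{eq:holder}
\E\prod_iF_i\le\prod_i\|\mathsf T_i'\|_{n_\beta}/\|\mathsf T\|_{n_\beta}.
\end{equation}

\begin{lemma}\label{lm:free}
There is $w_0>0$ with the following property. Let $S\subset\Lambda$ be a nonempty set of points at mutual distances at least $1$, and let
\[
\kappa(x,y)=w\sum_{u\in S}e^{-|x-u|-|y-u|},\qquad w\le w_0 .
\]
Let $F=\sum_{\mathcal P}\Psi(\mathcal P,\mathcal P^c)$, where $\mathcal P$ runs over the subsets of the paths in a window and $\Psi\ge0$. Suppose that, for all $k\ge0$, all endpoints and every family $\Omega''$ of other paths,
\[
\int\Psi(\{\omega_1,\dots,\omega_k\},\Omega'')\prod_i\mathsf W^{t_0}_{x_iy_i}(d\omega_i)\le\prod_i\kappa(x_i,y_i).
\]
Then $F$ contributes a factor at most $e^{C(Nw+1)|S|}$ in \eqref{eq:holder}.
\end{lemma}

\begin{proof}
Drop all interactions involving $\mathcal P$. With $\kappa'=e^{4\pi t_0}\kappa$, this bounds $\mathsf T_F$ pointwise by
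\[
\mathsf T'=\sum_k\frac1{k!}\int\prod_i\kappa'(x_i,y_i)\;a_{x_1}^*\cdots a^*_{x_k}\,\mathsf T\,a_{y_1}\cdots a_{y_k}\,dx\,dy=\Gamma(\mathsf J)(\mathsf T\otimes1)\Gamma(\mathsf J)^* .
\]
Here $\mathsf J:L^2(\Lambda)\oplus\operatorname{ran}\kappa'\to L^2(\Lambda)$ is the map $(f,g)\mapsto f+\sqrt{\kappa'}g$. For $w_0$ small we have $\kappa'\le1/4$. Schur's test gives $4\kappa'\le\tau:=Cw\sum_ue^{-|\cdot-u|}$. Hence
\[
\mathsf J^*\mathsf J\le(1+4\kappa')\oplus(\kappa'+\tfrac14)\le e^\tau\oplus\tfrac12 .
\]
Since $\kappa'$ has rank at most $|S|$, it follows that $\|\mathsf T'\|_{n_\beta}\le2^{|S|}\|\Gamma(e^{\tau/2})\mathsf T^{1/2}\|_{2n_\beta}^2$. Lemma \ref{lm:gauge}, \eqref{eq:logZ} and Proposition \ref{prop:density} i) complete the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:regular}}

In each window, $S$ will be the set of centers of the cells under consideration. The hypothesis of Lemma \ref{lm:free} is checked using the fact that the heat kernel is at most $Ce^{-|x-y|}$ for times in $[t_0/4,t_0]$. Put $k=\lceil\log^2N\rceil$.

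\emph{Condition (R1).} Take $\Psi=\prod_{\omega\in\mathcal P}\varphi(\omega)$, so that $F=\prod_\omega(1+\varphi(\omega))$. Let $\varphi$ be the indicator that $\omega(s)$ lies in one of the cells. The lemma applies with $w=C\ell^2$. By Chebyshev's inequality, violating (R1) costs $2^{-C_1\bar n}e^{C(\bar n+1)}$ per cell.

\emph{Condition (R2).} We treat the two time directions separately. Let $h_Q(\omega)$ be the integral over $x\in Q$ of the probability that the Brownian motion from $(x,s)$ hits $\omega$. Let $h$ be the same integral over $\Lambda$; it is at most a conditional expectation of $\mathcal S$. For $t=cN/\theta$, take
\[
\varphi=e^{t\sum_Qh_Q}-1\le t\sum_Qh_Q\,e^{th}.
\]
Integrating over the position of $\omega$ at time $s$ produces a factor $\ell^2\mathcal S$. The diameters of the two steps have Gaussian tails. By \eqref{eq:sausage} and H\"older's inequality, the lemma again applies with $w=C\ell^2$. If (R2) fails, then $t\sum_\omega h_Q(\omega)>cC_1\bar n$. This is negligible for $C_1$ large.

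\emph{Condition (R3).} We may assume (R1) and (R2) within distance $20\varrho$ and time $10\theta$. These conditions persist when paths are removed. Suppose that $Q$ contains $x_*>\theta^{1/4}\bar n$ exceptional points.

The quantity $\dg(x)$ is a sum of nonnegative contributions from the paths in the window. Choose $k$ exceptional points at random. For each of them, the other $k-1$ chosen paths account on average for a fraction at most $k/(x_*-1)$ of $\dg(x)$. Hence, for at least half of the choices, every chosen point retains $\dg>\theta^{1/2}/2$ when the other chosen paths are ignored.

Now replace a chosen path by a free path through $Q$. The steps of the unchosen paths contribute at most $C\theta$ to the mean of $\dg$, by (R2). Their ghosts contribute at most $C\bar n\,\ell^{-2}\theta/N=C\theta$, by (R1) and \eqref{eq:sausage}. The contribution of the path itself is $o(1)$, because planar Brownian motion does not hit points. By Markov's inequality, the free paths through $Q$ with $\dg>\theta^{1/2}/2$ have a kernel as in Lemma \ref{lm:free} with $w=C\ell^2\theta^{1/2}$.

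Give each chosen path the weight $t=k/(\bar n\theta^{1/2})$, so that $w=Ck/N$. The lemma bounds the probability, per cell, by
\[
2e^{Ck}\Big[\binom{\lceil\theta^{1/4}\bar n\rceil}kt^k\Big]^{-1}\le(C\theta^{1/4})^k .
\]
This is negligible for $\theta$ small.

\emph{Condition (R4).} We first find many paths near $Q$. Let $w$ and a square $B$ centered at $Q$ be as in Proposition \ref{prop:density} ii). Apply \eqref{eq:holder} to $\exp(-w\int\cN_B\,dt)$, and use \eqref{eq:logZ}. Outside a negligible event, the time average of $\cN_B$ over the window is at least $N|B|/4$. In particular, at least $4N$ paths visit $B$.

The paths that visit $B$ and leave the concentric disc of radius $R_2$ have a kernel as in Lemma \ref{lm:free}, with a coefficient $w(R_2)$ that tends to zero as $R_2\to\infty$. Give them the weight $w_0/w(R_2)$. For a large constant $R_2$, the lemma shows that there are at most $N$ of them, outside a negligible event.

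Let $t_1<t_0/4$ be a small constant, which we take to be a multiple of $\theta$. We may assume (R1)--(R3) in the disc of radius $3R_2$ throughout the window. Then at least $N$ paths stay in the disc of radius $R_2$ and are not exceptional at the times $s\pm t_1$. Call these paths \emph{usable}.

Fix a type, and ignore the marks for now. We replace the part of a usable path in $[s-t_1,s+t_1]$ by a random path with the same endpoints $x,y$. Choose two points uniformly in the cells prescribed by the type. Join them by a confined bridge starting at time $s$, and connect them to $x$ and $y$ by Brownian bridges. The measure $\mathsf W_{xy}^{2t_1}$ has mass at most $C/t_1$ and dominates $c(t_1)\ell^2$ times the law of this path.

We claim that, with probability at least $1/2$, the new path stays in the disc of radius $2R_2$ and hits no other path. For $t_1$ and then $\theta$ small, it stays in this disc and all its steps have displacement at most $\theta^{1/4}$, with probability close to one. On this event, a step in the first half of either connecting bridge, given its starting point, has density at most $3$ with respect to Wiener measure. The same holds backward in time in the second halves.

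Except for the first and last steps of the new path, the point on which we condition has a density $\rho_0$ with $\sum_{Q'}\ell^2\sup_{Q'}\rho_0\le C$. By (R2), each such step hits another path with probability at most $C\theta$. The same bound holds for the confined bridge. The first and last steps are each unconfined or hit another path with probability at most $3(\eps+\theta^{1/2})$. The sum of these bounds is $Ct_1+6(\eps+\theta^{1/2})$, with $C$ independent of $t_1$. This proves the claim, and we may include confinement of the first and last steps in the successful event.

Now replace $k$ usable paths at once. Two new paths hit each other away from their first and last steps with probability at most $C(\theta)/N$, by \eqref{eq:sausage}. Since the endpoints are not exceptional, the same bound holds for the first and last steps on average over pairs of usable paths. Hence there are at least $(N/4)^k$ ordered $k$-tuples for which the replacement creates no hit with probability at least $2^{-k-1}$.

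Suppose that fewer than $c_3\bar n$ paths have the geometry of the given type at $(Q,s)$. After the replacement there are at most $c_3\bar n+k$ such paths. So the replaced tuple can be recovered in at most $(c_3\bar n+k)^k$ ways. Replacements for different elements of a separated set do not interact. We integrate out the old parts, dropping their interactions, and compare the weights. The probability per cell is at most
\[
\Big(\frac{C\,(c_3\bar n+k)}{\ell^2N}\Big)^k\le2^{-k},
\]
if $c_3$ is small. The constant $c_3$ does not depend on $\theta$.

Finally, these paths carry the marks required by the type independently, each with probability at least $\eps(1-\eps)^2$. Chernoff's bound gives (R4). \qed

\subsection{Proof of Proposition \ref{prop:lln}}

Let $\varphi\ge0$ be a bounded functional of a step starting in $Q$, such that $\kappa(x,y)=\mathsf W^\theta_{xy}(\varphi)$ is piecewise continuous. Let $Y_\varphi$ be the sum of $\varphi$ over the steps in one slab. We estimate its first two factorial moments by dropping the interactions of the selected steps, and we majorize $\kappa$ by a step function on a fine partition into squares.

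This leads to the positive form $Z^{-1}\Tr(e^{-(\beta-\theta)\cK}O^*e^{-\theta\cK}O')$, where $O,O'$ are products of annihilation operators of indicators of the small squares. By convexity in $\theta$, its value at $O=O'$ is at most $\max(\langle O^*O\rangle,\langle OO^*\rangle)$. Cauchy--Schwarz and Proposition \ref{prop:density} iii) therefore give
\[
\E Y_\varphi^{\,l}\le(e^{4\pi\theta l}+o(1))\Big(N\iint\kappa\Big)^l,\qquad l=1,2 .
\]
Applying the case $l=1$ to $\|\varphi\|_\infty-\varphi$ gives $\E Y_\varphi\ge N\iint\kappa-(C\theta+o(1))\|\varphi\|_\infty\bar n$. For the functional in the proposition, without marks, $\|\varphi\|_\infty\le C$ and $N\iint\kappa=\bar n$. Hence $\E(Y_\varphi/\bar n-1)^2\le C\theta+o(1)$. The marks retain each term independently with probability $(1-\eps)^2$. \qed

\appendix
\section{Properties of the Local Density}\label{app}

We prove Proposition \ref{prop:density}. Let $E^{\rm N}(n,R)$, $E^{\rm P}(n,R)$ and $E^{\rm D}(n,R)$ be the ground state energies of $n$ particles with the interaction in \eqref{eq:K}, in a square of side $R$ with Neumann, periodic and Dirichlet boundary conditions. We use two known facts.

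First, for fixed $R$ and $n/(NR^2)\to s>0$, the finite volume bounds of Lieb and Yngvason \cite{LY} (see also \cite{LSY}) give
\begin{equation}\label{eq:LY}
\lim_{N\to\infty}E^{\rm N}(n,R)/N=\lim_{N\to\infty}E^{\rm P}(n,R)/N=2\pi s^2R^2 .
\end{equation}
Second, $E^{\rm D}(n,R+2b)\le E^{\rm P}(n,R)+4n/b^2$ for $0<b<R/2$; see \cite[Lemma 4]{MS}. Taking $b=\sqrt R$, we find a Dirichlet state with $\lfloor NR^2\rfloor$ particles in a square of side $R-1$, for which the expectation of $\cK$ is at most
\begin{equation}\label{eq:dir}
-NR^2(2\pi-CR^{-1/2}-o(1)).
\end{equation}

The energy $E^{\rm N}$ is superadditive in $n$. The Neumann Hamiltonian $H^{\rm N}$ is at least $(1-\eps')E^{\rm N}$ plus $\eps'$ times the kinetic energy, and the latter term has a canonical partition function bounded uniformly in $n$ and $\beta\ge\beta_0$. Hence, for fixed $\lambda$ and bounded continuous $F$,
\begin{equation}\label{eq:press}
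\frac1{\beta NR^2}\log\Tr e^{-\beta(H^{\rm N}-\lambda\cN-NR^2F(\cN/NR^2))}\le\sup_{s\ge0}\big[\lambda s+F(s)-2\pi s^2\big]+o(1).
\end{equation}
By Neumann bracketing, this also shows that the partition functions used in this paper are finite.

Let $\cF_W$ be the free energy functional whose minimizer is the state $\langle\cdot\rangle_W$. Let $B$ be a square of side $R$, and let $B'$ be the concentric square of side $R+2$. Choose smooth $\chi_1,\chi_2$ with bounded gradients and $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ on $B$ and $\chi_1=0$ outside $B'$. Let $\Gamma_1,\Gamma_2$ be the corresponding Fock space localizations of the Gibbs state \cite{Le}.

The IMS formula, the positivity of $V$ and the subadditivity of entropy give
\[
\min\cF_W\ge\cF_W(\Gamma_1)+\cF_W(\Gamma_2)-C\langle\cN_{B'\setminus B}\rangle_W .
\]
We use $\Gamma_0\otimes\Gamma_2$ as a trial state, where $\Gamma_0$ is supported in $B$ at distance at least $1/2$ from its boundary. Then $\cF_W(\Gamma_2)$ cancels. We bound $\cF_W(\Gamma_1)$ from below by \eqref{eq:press}. For $|W|\le w$ and any fixed $\lambda\ge-4\pi$, this yields
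\begin{equation}\label{eq:local}
\lambda\langle d\Gamma(\chi_1^2)\rangle_W\le N|B'|\Big(\frac{(4\pi+w+\lambda)^2}{8\pi}+o(1)\Big)+\cF_W(\Gamma_0)+C\langle\cN_{B'\setminus B}\rangle_W .
\end{equation}

For i), take for $B$ a unit square with maximal mean particle number, and for $\Gamma_0$ the vacuum. If $\lambda$ is large, the last term in \eqref{eq:local} is absorbed by the left side.

For ii), take the state in \eqref{eq:dir} and $\lambda=\pm\eps$. Using i), we obtain
\[
\pm\eps\,\big(\langle\cN_B\rangle_W-N|B|\big)\le N|B|\Big(\frac{\eps^2}{8\pi}+Cw+CR^{-1/2}+o(1)\Big),
\]
which gives the claim for $w$ small and $R$ large.

For iii), tiling $\Lambda$ with the states in \eqref{eq:dir} shows that $\log Z\ge\beta NL^2(2\pi-o(1))$. Now tile $\Lambda$ by Neumann squares of the given size, and apply \eqref{eq:press} with $\lambda=4\pi$ and $F(s)=\min(1,(s-1)^2)$. The supremum is still $2\pi$. The Peierls--Bogoliubov inequality and translation invariance give $\langle F(\cN_Q/N|Q|)\rangle\to0$. Since $L\to\infty$, the requirement that the side of $Q$ divide $L$ is removed by comparison with slightly smaller and larger squares.

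Finally, let $\tau(x)=e^{-|x|}$. Lemma \ref{lm:gauge} with $t=t_0$, H\"older's inequality and i) give
\[
\langle\Gamma(e^\tau)\rangle\le\big(Z(\tau/t_0+|\nabla\tau|^2)/Z\big)^{t_0/\beta}\le e^{CN}.
\]
This proves the tail bound, and hence convergence in every $L^p$. \qed

\end{document}
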